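\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{subsection}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\Zpb}{\overline{\Z}_p}
\newcommand{\Qpb}{\overline{\Q}_p}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\GSp}{\mathrm{GSp}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Rep}{\mathrm{Rep}}
\newcommand{\tor}{\mathrm{tor}}
\newcommand{\aut}{\mathrm{aut}}
\newcommand{\univ}{\mathrm{univ}}
\newcommand{\cm}{\mathrm{cm}}
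\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}

\title{Torsion representations arising from\\ global crystalline representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Caruso and Liu asked whether every torsion representation of the Galois group of a $p$-adic field is a quotient of two lattices in a semi-stable representation. We study the global form of this problem, in which no new ramification is allowed. Let $p$ be an odd prime and $S$ a finite set of primes containing $p$ and at least one other prime. First we prove that every torsion $\Z_p$-representation of $\Gal(\overline{\Q}/\Q)$ unramified outside $S$ is a quotient of two lattices in a pure representation which is crystalline at $p$ and unramified outside $S$. No hypothesis of oddness, self-duality, semisimplicity or large image is made. Secondly, we show that the reductions modulo $p$ of potentially automorphic crystalline representations unramified outside $S$ cut out the whole maximal extension of $\Q$ unramified outside $S$. The proofs use Galois representations built from Heisenberg groups.
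\end{abstract}

\tableofcontents

\section{Introduction}

Integral $p$-adic Hodge theory describes lattices in semi-stable representations, and hence their quotients, by objects of linear algebra such as the $(\varphi,\hat G)$-modules of T.~Liu \cite{Li}. X.~Caruso and T.~Liu asked whether these quotients exhaust the torsion representations of the Galois group of a $p$-adic field (\cite{CL}, Question 5.5). The same question motivates Y.~Ozeki's theory of torsion $(\varphi,\hat G)$-modules \cite{Oz}. For finite extensions of $\Q_p$ it was answered affirmatively by H.~Gao and T.~Liu \cite{GL}, and M.~Emerton and T.~Gee later showed that a mod $p$ representation has a crystalline lift of the same dimension \cite{EG}.

This paper treats the corresponding global problem. Let $S$ be a finite set of primes containing $p$, let $\Q_S$ be the maximal extension of $\Q$ unramified outside $S\cup\{\infty\}$, and put $G_S=\Gal(\Q_S/\Q)$. We ask:
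\begin{quotation}
Is every torsion $\Z_p$-representation of $G_S$ a quotient of two lattices in a $p$-adic representation of $G_S$ which is crystalline at $p$?
\end{quotation}
A torsion representation is always a quotient of two lattices in an Artin representation, but an Artin representation is crystalline only if it is unramified at $p$. So the problem is to exchange all the ramification at $p$ for Hodge--Tate weights without creating ramification elsewhere.

Consider pairs $(E,\rho)$, where $E\subset\Q_S$ is a CM field unramified at $p$, and $\rho$ is an irreducible conjugate self-dual $p$-adic representation of $\Gal(\Q_S/E)$ which is crystalline above $p$ and potentially automorphic (see Section 2.5). Let $\Rep^{\aut}(G_S)$ be the category of $\Q_p$-representations generated by the $\Ind_E^{\Q}\rho$ under direct sums, tensor products and subquotients. Its objects are semisimple, crystalline at $p$, and pure of weight $0$. Let $\Rep_{\tor}(G_S)$ be the category of torsion $\Z_p$-representations of $G_S$. We have full subcategories
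\[
\Rep^{\aut}_{\tor}(G_S)\subset\Rep^{\mathrm{cris}}_{\tor}(G_S)\subset\Rep_{\tor}(G_S)
\]
formed by the quotients of two stable lattices in an object of $\Rep^{\aut}(G_S)$, and in a representation of $G_S$ crystalline at $p$, respectively. Our first main result is that they coincide.

\begin{theorem}\label{MThm1}
Suppose that $p$ is odd and that $S$ contains a prime other than $p$. Then
\[
\Rep^{\aut}_{\tor}(G_S)=\Rep^{\mathrm{cris}}_{\tor}(G_S)=\Rep_{\tor}(G_S).
\]
\end{theorem}

\noindent
We compare this with the known ways of constructing geometric lifts. The method of R.~Ramakrishna (\cite{Ra}, \cite{FKP}) needs an oddness hypothesis and enlarges $S$. The method of C.~Khare and J.-P.~Wintenberger (\cite{KW}, \cite{BLGGT}, \cite{BG}) keeps $S$ fixed, but it applies to odd, self-dual, irreducible representations with adequate image. If the dimension is kept fixed, some restriction is necessary: under mild hypotheses an even two-dimensional representation has no geometric lift with distinct Hodge--Tate weights \cite{Cal}. Theorem \ref{MThm1} says that all these restrictions disappear when the dimension is allowed to grow, and that $S$ can still be kept fixed.

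We deduce Theorem \ref{MThm1} from the following statement on number fields.

\begin{theorem}\label{MThm2}
Suppose that $p$ is odd and let $\ell\in S$, $\ell\ne p$. Let $L\subset\Q_S$ be a number field. Then there exist a field $E=\Q(\zeta_{\ell^k})$ and a representation $\rho\colon\Gal(\Q_S/E)\to\GL_n(\Zpb)$ with the following properties.

\noindent
$(1)$ $\rho$ is conjugate self-dual and potentially automorphic.

\noindent
$(2)$ $\rho$ is crystalline with regular Hodge--Tate weights at every place above $p$.

\noindent
$(3)$ The reduction $\bar\rho$ is irreducible, and the field cut out by its projectivization contains $L$.
\end{theorem}

\noindent
For example, every number field ramified only at $2$ and $p$ lies in the field cut out modulo $p$ by a pure representation which is crystalline at $p$ and has $2$-power conductor. We also obtain an analogue of the Peter--Weyl theorem.

\begin{corollary}\label{dense}
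Under the hypotheses of Theorem \ref{MThm1}, the matrix coefficients of the objects of $\Rep^{\aut}(G_S)$ are dense in the space of continuous functions $G_S\to\Q_p$.
\end{corollary}

\noindent
G.~Chenevier and L.~Clozel proved that $G_{\Q_p}\to G_S$ is injective under the same hypothesis on $S$ \cite{CC}. With their result, we can answer the local question by global representations with prescribed ramification.

\begin{corollary}\label{local}
Let $p$ be odd, let $K$ be a finite extension of $\Q_p$, and let $\ell\neq p$ be any prime. Every torsion $\Z_p$-representation of $G_K$ is a quotient of two $G_K$-stable lattices in an object of $\Rep^{\aut}(G_{\{p,\ell\}})$.
\end{corollary}

The difficulty in Theorem \ref{MThm2} is that we have no control over the Galois group of $L$. It may have normal $p$-subgroups, and its irreducible representations need not be odd, self-dual or adequate. We therefore enlarge $L$ inside $\Q_S$ so that the Galois group acquires a normal Heisenberg $\ell$-group, on which it acts in a way that detects $L$. The Schr\"odinger representation of the Heisenberg group extends to an odd conjugate self-dual Galois representation. It is irreducible on a normal subgroup of order prime to $p$, and this suffices for the Taylor--Wiles method, whatever $L$ is.

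We then lift this representation by the method of Khare and Wintenberger, following \cite{BLGGT} and using M.~Harris' tensor product trick \cite{Ha} and the local lifts of \cite{EG}. Our residual images may have quotients of order $p$, which adequacy forbids. For this reason we replace one step in the proofs of J.~Thorne's automorphy lifting theorems \cite{Th1}, namely the choice of Taylor--Wiles primes. The cases $p=2$ and $S=\{p\}$ are not treated.

The paper is organized as follows. Section 2 collects the results which we quote. In Section 3 we weaken the hypothesis of adequacy, and in Section 4 we prove a lifting theorem. In Section 5 we construct the Heisenberg representations and prove the results stated above.\\

\noindent
{\bf Convention.}
From now on $p$ is odd. Representations, cocycles and cohomology groups are continuous. A torsion representation has finite cardinality. CM fields are totally imaginary.

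\section{Preliminaries}

In this section we fix notation and state the known results on which the proofs rest.

\subsection{Notation}

Let $\cO$ be the ring of integers of a finite extension of $\Q_p$ in $\Qpb$, and $\F$ its residue field. We enlarge $\cO$ whenever necessary. A bar denotes reduction. Let $\epsilon$ be the $p$-adic cyclotomic character, of Hodge--Tate weight $-1$, and put $\omega=\bar\epsilon$. A de Rham representation is {\it regular} if its Hodge--Tate weights at each embedding are distinct. Fix an isomorphism $\iota\colon\Qpb\simeq\mathbb{C}$.

We write $E/F$ for a CM field $E$ with maximal totally real subfield $F$, and $\delta=\delta_{E/F}$ for its quadratic character. The letter $c$ denotes a complex conjugation.

\subsection{Polarized representations}

Let $\cG_n=(\GL_n\times\GL_1)\rtimes\{1,j\}$, where $j(g,a)j^{-1}=(a\,{}^tg^{-1},a)$. Let $\nu\colon\cG_n\to\GL_1$ be given by $\nu(g,a)=a$ and $\nu(j)=-1$. A {\it polarized representation} for $E/F$ over a ring $A$ is a homomorphism $r\colon G_F\to\cG_n(A)$ such that $G_E$ is the inverse image of the identity component, and the {\it multiplier} $\nu\circ r$ is totally odd. We denote by $r^\circ\colon G_E\to\GL_n(A)$ the underlying representation, and use the same notation for decomposition groups.

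The module $\ad r=M_n(A)$ is defined by letting $(g,a)$ act by conjugation by $g$, and $j$ by $X\mapsto-{}^tX$. Thus $G_F$ acts on the scalar matrices through $\delta$.

The following constructions commute with change of coefficients (\cite{BLGGT}, Section 1.1).
\begin{itemize}
\item[(P1)] If $r,r'$ are polarized with multipliers $\mu,\mu'$, then $r^\circ\otimes r'^\circ$ underlies a polarized representation $r\otimes r'$ with multiplier $\mu\mu'\delta$. The map $\ad r\to\ad(r\otimes r')$, $X\mapsto X\otimes1$, is $G_F$-equivariant.
\item[(P2)] Let $M\supset E$ be a CM field, $\mu$ a totally odd character of $G_F$, and $\theta$ a character of $G_M$ with $\theta\theta^c=\mu|_{G_M}$. Then $\Ind_M^E\theta$ underlies a polarized representation with multiplier $\mu$.
\item[(P3)] If $r$ is polarized, then $\Ind_E^Fr^\circ$ is the composite of $r$ with a homomorphism $\cG_n\to\GSp_{2n}$ which preserves multipliers.
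\item[(P4)] If $s\colon G_F\to\GSp_{2n}(A)$ has totally odd multiplier and $E'/F$ is any CM quadratic extension, then $s|_{G_{E'}}$ underlies a polarized representation $\hat s$ for $E'/F$ with the same multiplier.
\end{itemize}

\subsection{Local lifts}

Let $K$ be a finite extension of $\Q_p$. Let $\rho,\rho'\colon G_K\to\GL_n(\Zpb)$ be crystalline, with the same reduction and the same Hodge--Tate weights. We write $\rho\sim\rho'$ if they lie on the same irreducible component of the geometric generic fibre of the crystalline lifting ring \cite{Ki}. These components are disjoint.

The relation $\sim$ depends only on the conjugacy classes of $\rho$ and $\rho'$. It is compatible with restriction, duals, direct sums and tensor products, and it holds for any two crystalline characters with the same reduction and weights. A potentially crystalline $\rho$ is {\it potentially diagonalizable} if $\rho|_{G_{K'}}\sim\bigoplus_i\chi_i$ for some finite extension $K'/K$ and some crystalline characters $\chi_i$. For all this see \cite{BLGGT}, Section 1.4.

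\begin{theorem}[\cite{EG}, Theorem 6.4.4]\label{EG}
Every representation $G_K\to\GL_n(\overline{\F}_p)$ has a lift to $\GL_n(\Zpb)$ which is crystalline, regular and potentially diagonalizable.
\end{theorem}

\subsection{Deformation rings}

Suppose that $E/F$ is unramified above $p$. Let $\bar r$ be a polarized representation over $\F$ with $\bar r^\circ$ absolutely irreducible, and let $\mu$ be a de Rham lift of its multiplier. Let $\Sigma$ be a finite set of finite places of $F$, containing those above $p$, outside which $\bar r$ and $\mu$ are unramified.

For $v\in\Sigma$ consider the $\cG_n$-valued lifts of $\bar r|_{G_{F_v}}$ with multiplier $\mu$. By \cite{BG}, Theorem A, the generic fibre of the lifting ring is equidimensional of dimension $n^2$ if $v\nmid p$. If $v\mid p$, the generic fibre of a crystalline lifting ring with regular weights is equidimensional of dimension $n^2+[F_v:\Q_p]n(n-1)/2$. The place $v$ need not split in $E$.

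For each $v$, choose a geometrically irreducible component of such a generic fibre, and let $R_v$ be the corresponding reduced $\cO$-flat quotient. Let $R$ be the universal ring for the deformations of $\bar r$ which have multiplier $\mu$, are unramified outside $\Sigma$, and factor through $R_v$ at each $v\in\Sigma$. Let $r^{\univ}$ represent the universal deformation.

\begin{proposition}\label{ring}
$(1)$ If $H^0(G_F,\ad\bar r(1))=0$, then $\dim R\ge1$.

\noindent
$(2)$ Let $\mathfrak a\subset R$ be an ideal containing $p$. If $r^{\univ}\bmod\mathfrak a$ has finite image, then $R/\mathfrak a$ is Artinian.
\end{proposition}

\begin{proof}
(1) This is the argument of \cite{BG}, Theorem B. The ring framed at $\Sigma$ is a power series ring over $R$ in $n^2\#\Sigma$ variables. It has a presentation over $\widehat\bigotimes_vR_v$ in which the number of relations exceeds the number of variables by at most $[F:\Q]n(n-1)/2$. Finally,
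\[
\dim\widehat{\textstyle\bigotimes}_vR_v=1+n^2\#\Sigma+[F:\Q]n(n-1)/2.
\]

\noindent
(2) Let $\mathfrak q\supset\mathfrak a$ be a prime ideal. The traces of $r^{\univ,\circ}$ in $R/\mathfrak q$ are algebraic over $\F$, so they lie in $\F$. These traces generate $R$ topologically (\cite{CHT}, Lemma 2.1.12). Hence $R/\mathfrak q=\F$.
\end{proof}

\subsection{Automorphic Galois representations}

A representation of $G_E$ is {\it automorphic} if it is attached, via $\iota$, to a regular algebraic, essentially conjugate self-dual, cuspidal automorphic representation $\pi$ of $\GL_n(\A_E)$. It is {\it potentially automorphic} if it becomes automorphic over a finite CM extension of $E$. We apply these words to $r$ when they apply to $r^\circ$. We use the following facts.
\begin{itemize}
\item[(A1)] Automorphy is preserved by twists by algebraic characters, and by solvable Galois CM base change provided that the restriction is irreducible (\cite{BLGGT}, Section 2.2). Such a base change of an $\iota$-ordinary $\pi$ is $\iota$-ordinary \cite{Ge}.
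\item[(A2)] Let $M/E$ be an abelian CM extension and $\rho$ a representation of $G_M$. Suppose that $\Ind_M^E\rho$ is irreducible and regular, and underlies a polarized representation. If it is automorphic, then so is $\rho$ (\cite{BLGGT}, Lemma 2.2.4). If $M/E$ is cyclic, the converse holds \cite{AC}.
\item[(A3)] Automorphic representations of $G_E$ are pure and satisfy local-global compatibility at all finite places (\cite{Car1}, \cite{Car2}).
\end{itemize}

\begin{theorem}[\cite{BLGGT}, Theorem 3.1.2]\label{potaut}
Let $F$ be totally real, let $\bar s\colon G_F\to\GSp_{2n}(\F)$ have multiplier $\omega^{1-2n}$, and let $\Omega/F$ be a finite Galois extension. There is a finite totally real extension $F'/F$, linearly disjoint from $\Omega$, such that the semisimplification of $\bar s|_{G_{F'}}$, with its multiplier, comes from an $\iota$-ordinary, regular algebraic, essentially self-dual, cuspidal representation of $\GL_{2n}(\A_{F'})$.
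\end{theorem}

\begin{theorem}[\cite{KLS}, Theorem 4.5 and Section 5]\label{KLS}
Let $\ell\ne p$ be a prime and $\sigma$ an irreducible symplectic representation of $G_{\Q_p}$ of dimension $d$ with finite image. There is a regular algebraic, self-dual, cuspidal representation $\Pi$ of $\GL_d(\A_{\Q})$, unramified outside $\{p,\ell\}$, such that $\Pi_p$ has parameter $\sigma$.
\end{theorem}

\noindent
Here $\Pi$ is the transfer of a generic cusp form on $\mathrm{SO}_{d+1}$ obtained from a Poincar\'e series. Its $\ell$-adic Galois representation is unramified outside $\{p,\ell\}$. The restriction of this representation to $G_{\Q_p}$ is the twist of $\sigma$ by an unramified character which sends Frobenius to an integral power of $\sqrt p$.

\subsection{Auxiliary fields and characters}

\begin{lemma}[\cite{CHT}, Lemma 4.1.2]\label{fields}
Let $F$ be totally real and $\Omega/F$ finite. Suppose that finite Galois extensions of finitely many non-archimedean completions of $F$ are given. Then they are the completions of a solvable totally real Galois extension of $F$ which is linearly disjoint from $\Omega$.
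\end{lemma}

\begin{lemma}\label{char}
Let $M$ be a CM field, $\Omega$ a number field, and $w$ an odd integer. Let $(h_\tau)_{\tau\colon M\to\Qpb}$ be integers with $h_\tau+h_{\tau c}=w$. There exist a de Rham character $\theta$ of $G_M$ and a prime $q\ne p$ such that:

\noindent
$(1)$ $\theta$ has Hodge--Tate weights $h_\tau$, and $\theta\theta^c=\epsilon^{-w}$;

\noindent
$(2)$ $q$ splits completely in $M$ and is unramified in $\Omega$;

\noindent
$(3)$ $\bar\theta$ is ramified at exactly two places $\mathfrak q,c\mathfrak q$ above $q$, with inertial images of odd order.
\end{lemma}

\begin{proof}
Let $M^+$ be the maximal totally real subfield of $M$. Consider the character $\prod_\tau(\iota\tau)^{-h_\tau}$ of $M_\infty^\times$ and the character $\|\cdot\|^{-w}\delta_{M/M^+}$ of $\A_{M^+}^\times$. They agree on the intersection of the two groups, because $w$ is odd. Since $M^\times\cap M_\infty^\times\A_{M^+}^\times=(M^+)^\times$, they define a character of a closed subgroup of $\A_M^\times/M^\times$. Any extension of it gives a character $\theta_0$ satisfying (1).

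Choose an odd prime $t\ne p$, and a prime $q\equiv1\bmod t$ which satisfies (2) and above which $\theta_0$ is unramified. By the Grunwald--Wang theorem, there is a character $\xi$ of $G_M$ of order $t$ which is ramified at exactly one place above $q$. Put $\theta=\theta_0\xi/\xi^c$.
\end{proof}

\section{Automorphy lifting for quasi-adequate representations}

If a representation cuts out a field containing $\sqrt[p]{p}$, its image over $E(\zeta_p)$ has a quotient of order $p$ for every CM field $E$. Such an image is not adequate in the sense of \cite{Th1}. In this section we isolate the part of adequacy which is needed.

\subsection{Quasi-adequate representations}

Let $\bar r\colon G_F\to\cG_n(\F)$ be polarized, and assume that $\F$ contains the eigenvalues of all elements of $\bar r^\circ(G_E)$. Denote by $\Omega(\bar r)$ the extension of $F$ cut out by $\ad\bar r$ and $\omega$. It contains $E(\zeta_p)$.

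\begin{definition}
We call $\bar r$ {\it quasi-adequate} if
\begin{enumerate}
\item[(i)] $p\nmid n$ and $E\not\subset F(\zeta_p)$,
\item[(ii)] the semisimple elements of $\bar r^\circ(G_{E(\zeta_p)})$ span $M_n(\F)$,
\item[(iii)] $H^1(\Gal(\Omega(\bar r)/F),\ad\bar r(1))=0$.
\end{enumerate}
\end{definition}

These conditions are preserved by twists, and by totally real extensions of $F$ linearly disjoint from $\Omega(\bar r)$. Since inflation is injective, (iii) follows from the same vanishing for any larger Galois extension of $F$. By (ii), the $G_{E(\zeta_p)}$-invariants of $\ad\bar r$ are the scalars. As $\delta\ne1$ and $\delta\omega\ne1$, we obtain
\begin{equation}\label{H0}
H^0(G_F,\ad\bar r)=H^0(G_F,\ad\bar r(1))=0.
\end{equation}

\begin{lemma}\label{TW}
Let $\bar r$ be quasi-adequate, let $m\ge1$, and let $\phi$ be a cocycle with non-zero class in $H^1(G_F,\ad\bar r(1))$. There exists $\sigma\in G_{E(\zeta_{p^m})}$ such that $\bar r^\circ(\sigma)$ is semisimple and $\tr(e\,\phi(\sigma))\ne0$ for the projector $e$ onto one of its eigenspaces.
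\end{lemma}

\begin{proof}
Put $\Omega=\Omega(\bar r)$ and $\Omega_m=\Omega(\zeta_{p^m})$. The group $\Gal(\Omega_m/\Omega)$ is central in $\Gal(\Omega_m/F)$. By (\ref{H0}), it has no non-zero equivariant homomorphism to $\ad\bar r(1)$. The inflation-restriction sequence and (iii) give $H^1(\Gal(\Omega_m/F),\ad\bar r(1))=0$. Hence $\phi(\tau)\ne0$ for some $\tau\in G_{\Omega_m}$.

The subgroup $\bar r^\circ(G_{E(\zeta_{p^m})})$ is normal of $p$-power index in $\bar r^\circ(G_{E(\zeta_p)})$, so it contains all the semisimple elements of the latter group. By (ii), the eigenprojectors of these elements span $M_n(\F)$. Thus there is $\sigma_0\in G_{E(\zeta_{p^m})}$ such that $\bar r^\circ(\sigma_0)$ is semisimple and has an eigenprojector $e$ with $\tr(e\,\phi(\tau))\ne0$.

The matrix $\bar r^\circ(\tau)$ is scalar, and $\phi(\tau\sigma_0)=\phi(\tau)+\phi(\sigma_0)$. Therefore one of $\sigma_0$ and $\tau\sigma_0$ has the required property.
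\end{proof}

The next lemma is the analogue of \cite{BLGG}, Lemma A.3.1.

\begin{lemma}\label{tensor}
Let $\bar r$ be quasi-adequate. Let $\bar r'$ be a polarized representation of dimension $n'$ whose image has order prime to $p$, and suppose that $\bar r'^\circ$ is absolutely irreducible on $G_{\Omega(\bar r)}$. Then $\bar r\otimes\bar r'$ is quasi-adequate.
\end{lemma}

\begin{proof}
The hypotheses imply $p\nmid n'$, so (i) holds. Put $\Omega=\Omega(\bar r)$. Let $\sigma\in G_{E(\zeta_p)}$ be such that $\bar r^\circ(\sigma)$ is semisimple. The images of the elements of $\sigma G_\Omega$ under $\bar r^\circ\otimes\bar r'^\circ$ are semisimple, and they span $\bar r^\circ(\sigma)\otimes M_{n'}(\F)$ by Burnside's theorem. This gives (ii).

Let $\Omega'$ be the compositum of $\Omega$ and the field cut out by $\bar r'$. The group $\Gal(\Omega'/\Omega)$ has order prime to $p$, and its invariants in $\ad(\bar r\otimes\bar r')$ are $\ad\bar r\otimes1$. Hence
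\[
H^1(\Gal(\Omega'/F),\ad(\bar r\otimes\bar r')(1))=H^1(\Gal(\Omega/F),\ad\bar r(1))=0.\qedhere
\]
\end{proof}

\subsection{Thorne's theorems}

\begin{theorem}\label{Thorne}
In the situation of Section 2.4, suppose that $\Sigma$ consists of the places above $p$, that they split in $E$, and that $\bar r$ is quasi-adequate. Suppose that one of the following holds.

\noindent
$(\mathrm a)$ The representation $\bar r^\circ$, with its multiplier, comes from an $\iota$-ordinary $\pi$ which is ramified only at places split over $F$. Moreover, each $R_v$ has an ordinary point.

\noindent
$(\mathrm b)$ Some $\Zpb$-point of $R$ is automorphic.

\noindent
Then $R$ is a finite $\cO$-module, and all its $\Zpb$-points are automorphic.
\end{theorem}

\begin{proof}
In case (a), every point of $R_v$ is ordinary, since the ordinary locus of a crystalline lifting ring is a union of components (\cite{Ge}; \cite{BLGGT}, Section 1.4). In case (b), the automorphic representation is everywhere unramified by (A3). For adequate $\bar r$, the assertion is therefore contained in \cite{Th1}: Theorems 9.1 and 10.2 give case (a), and Theorems 7.1 and 10.1 give case (b).

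The proofs of these theorems begin with twists and with solvable base changes linearly disjoint from $\Omega(\bar r)$. These preserve quasi-adequacy. The patching arguments which follow use that $\bar r^\circ$ is absolutely irreducible and that $\zeta_p\notin E$, both of which hold here. Beyond this, they use adequacy only through \cite{Th1}, Proposition 4.4 (cf.\ \cite{Th2}, Section 7, where the hypothesis is changed in the same way). So it suffices to prove that proposition for quasi-adequate $\bar r$.

For each $m$, the proposition asks for a set $Q$ of places split in $E(\zeta_{p^m})$, together with an eigenspace of Frobenius at each $v\in Q$ on which Frobenius acts semisimply. The cardinality of $Q$ is a fixed integer, at least the dimension of the dual Selmer group. The requirement is a bound on the number of generators of the deformation ring of level $Q$.

This bound follows from the Euler characteristic formula, from (\ref{H0}), and from the vanishing of the dual Selmer group of level $Q$. The last group is the kernel of the map
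\[
[\phi]\longmapsto\bigl(\tr(e_v\,\phi(\mathrm{Frob}_v))\bigr)_{v\in Q}
\]
on the original dual Selmer group, where $e_v$ is the projector onto the chosen eigenspace. By Lemma \ref{TW} and the Chebotarev density theorem, as long as this kernel is non-zero we can lower its dimension by adding one place. Once it is zero, we reach the given cardinality by adding places which split completely in $\Omega(\bar r)(\zeta_{p^m})$.
\end{proof}

\section{A lifting theorem}

In this section we lift polarized representations which are irreducible on a normal subgroup of order prime to $p$. There is no condition on the quotient by this subgroup, and $n$ may be arbitrarily large compared with $p$.

\begin{theorem}\label{lift}
Suppose that $E/F$ is unramified above $p$ and that $E\not\subset F(\zeta_p)$. Let $r_0\colon G_F\to\cG_n(\cO)$ be a polarized representation with finite image and multiplier $\delta$, unramified outside a finite set $\Sigma$ containing the places above $p$. Put $\bar r=\bar r_0$, and assume the following.

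\noindent
$(1)$ There is a closed normal subgroup $N$ of $G_F$, contained in $G_{E(\zeta_p)}$, such that $\bar r^\circ(N)$ is absolutely irreducible and has order prime to $p$.

\noindent
$(2)$ For each $v\mid p$, $\bar r|_{G_{F_v}}$ has a lift $r_v$ with multiplier $\delta$ such that $r_v^\circ$ is crystalline, regular and potentially diagonalizable.

\noindent
Then $\bar r$ has a lift $r\colon G_F\to\cG_n(\Zpb)$ with multiplier $\delta$, unramified outside $\Sigma$, such that $r^\circ$ is crystalline and regular above $p$ and is potentially automorphic.
\end{theorem}

The proof occupies the rest of this section. Note that (1) implies $p\nmid n$.

\subsection{The deformation ring}

For $v\mid p$, let $R_v$ be the crystalline component through $r_v$. For the other $v\in\Sigma$, let $J_v$ be the kernel of $r_0$ on the inertia group. The group $G_{F_v}/J_v$ is an extension of $\widehat{\Z}$ by a finite group. With coefficients of characteristic zero it has $H^2=0$ and $\dim H^1=\dim H^0$. So the lifts which are trivial on $J_v$ form a space which is smooth of dimension $n^2$ at $r_0$. We may therefore choose a component $R_v$ on which $J_v$ acts trivially.

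Let $R$ be the ring of Section 2.4 for these choices and $\mu=\delta$. We have $(\ad\bar r(1))^N=\F(\delta\omega)$ and $\delta\omega\ne1$. Hence $\dim R\ge1$ by Proposition \ref{ring}. It is enough to show that $R$ is finite over $\cO$ and that its $\Zpb$-points are potentially automorphic.

\subsection{A quasi-adequate automorphic representation}

Let $\Omega$ be the field cut out by $\bar r$ and $\omega$, and let $P$ be the image of $N$ in $\Gal(\Omega/F)$. It is a normal subgroup of order prime to $p$.

The character $\delta\omega$ is totally even, so it cuts out a totally real field $F(\delta\omega)$. Let $\Omega^\flat$ be the maximal Galois $p$-extension of $F(\delta\omega)$ in $\Omega$. It is Galois over $F$, and it is totally real because $p$ is odd. By the Schur--Zassenhaus theorem, there is a subfield $F_1\subset\Omega^\flat$ of $p$-power degree over $F$ with $F_1F(\delta\omega)=\Omega^\flat$. Then $P\subset\Gal(\Omega/F_1)$ and $E\not\subset F_1(\zeta_p)$. The kernel of $\delta\omega$ on $\Gal(\Omega/F_1)$ is $\Gal(\Omega/\Omega^\flat)$, which has no quotient of order $p$. Hence
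\begin{equation}\label{H1}
H^1(\Gal(\Omega/F_1),\F(\delta\omega))=0.
\end{equation}

By Lemma \ref{char}, choose a de Rham character $\psi$ of $G_E$ with $\psi\psi^c=\epsilon^{1-2n}$ and $\bar\psi\ne\bar\psi^c$ on $G_\Omega$. For a lift $r$ of $\bar r$ with multiplier $\delta$, over any coefficient ring, put
\[
s(r)=\Ind_E^F(r^\circ\otimes\psi).
\]
By (P1)--(P3), it is symplectic with multiplier $\epsilon^{1-2n}$, and its restriction to $G_{F_v}$ depends only on $r|_{G_{F_v}}$. We take the weights of $\psi$ at conjugate embeddings so far apart that all the $s(r_v)$ are regular. They are also potentially diagonalizable.

Let $\Omega_1$ be the compositum of $\Omega$ and the field cut out by $\bar\psi$. It is Galois over $F$, and its degree over $\Omega$ is prime to $p$. By Theorem \ref{potaut}, there is a totally real extension $F_2/F_1$, linearly disjoint from $\Omega_1$, over which the semisimplification of $s(\bar r)$ comes from an $\iota$-ordinary representation $\pi$.

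Choose an imaginary quadratic field $E_0\not\subset\Omega_1F_2$ in which $p$ and all primes below the ramified places of $\pi$ split. For $i\ge2$ we write $E_i=E_0F_i$. Let $\hat s(r)$ be the polarized representation for $E_2/F_2$ attached to $s(r)$ by (P4), and put $\bar s=\hat s(\bar r)$.

\begin{lemma}\label{sadequate}
The representation $\bar s$ is quasi-adequate.
\end{lemma}

\begin{proof}
Condition (i) is clear. Both $\ad\bar s$ and $\omega$ factor through
\[
\Gamma=\Gal(\Omega_1E_2/F_2)=\Gal(\Omega_1/F_1)\times\Gal(E_2/F_2).
\]
Let $P_1\subset\Gal(\Omega_1/F_1)$ be the inverse image of $P$. It is a normal subgroup of order prime to $p$. The restriction of $\bar s^\circ$ to $P_1$ is the sum of $\bar r^\circ\bar\psi$ and $(\bar r^\circ\bar\psi)^c$. Both summands are absolutely irreducible. They are not isomorphic, since $\Gal(\Omega_1/\Omega)$ acts on them by different characters.

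As $E\not\subset F_1(\zeta_p)$, there is $\gamma\in\Gal(\Omega_1/F_1)$ of $2$-power order with $\omega(\gamma)=1$ and $\delta(\gamma)=-1$. It exchanges the two summands. So $\langle P_1,\gamma\rangle$ is absolutely irreducible, has order prime to $p$, and lies in the image of $G_{E_2(\zeta_p)}$. This proves (ii).

The space $(\ad\bar s)^{P_1}$ is spanned by the projectors onto the two summands, and $\Gal(\Omega_1/F_1)$ acts on it by $1\oplus\delta$. The first line consists of the scalars, on which $\Gal(E_2/F_2)$ acts by $-1$. Put $P_2=P_1\times\Gal(E_2/F_2)$. Then $(\ad\bar s(1))^{P_2}$ is either $0$ or $\F(\delta\omega)$. The order of $P_2$ is prime to $p$, and $\Gamma/P_2=\Gal(\Omega/F_1)/P$. Hence $H^1(\Gamma,\ad\bar s(1))=0$ by (\ref{H1}).
\end{proof}

\subsection{An ordinary lift}

By Lemma \ref{fields}, choose a solvable totally real extension $F_3/F_2$, linearly disjoint from $\Omega_1E_2$, with the following properties.
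\begin{itemize}
\item The extension $E_3/F_3$ is unramified at all finite places.
\item The restriction of $s(r^{\univ})$ to $G_{F_3}$ is unramified outside $p$. This is possible because $r^{\univ}$ and $\psi$ have finite inertial images away from $p$.
\item At every place $w\mid p$ of $F_3$, both $s(\bar r)$ and $\omega$ are trivial. Moreover, $s(r_v)|_{G_{F_{3,w}}}$ is crystalline and satisfies $s(r_v)|_{G_{F_{3,w}}}\sim\bigoplus_{i=1}^{2n}\chi_{w,i}$ for some crystalline characters $\chi_{w,i}$. Here $v$ is the place of $F$ below $w$.
\end{itemize}
Since $R_v$ is geometrically irreducible, the last relation holds with $r_v$ replaced by any $\Zpb$-point of $R_v$. We fix a place of $E_0$ above $p$, and use it to identify each $w$ with a place of $E_3$.

Choose an integer $C$ larger than all the differences of Hodge--Tate weights of the $s(r_v)$. Consider the deformations of $\bar s|_{G_{F_3}}$ with multiplier $\epsilon^{1-2n}$ which are unramified outside $p$ and lie, at each $w$, on the crystalline component through the ordinary point $\bigoplus_{i=1}^{2n}\epsilon^{-Ci}$.

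Their ring has dimension at least $1$ by Proposition \ref{ring}. Theorem \ref{Thorne} (a) applies to it, by Lemma \ref{sadequate} and base change of $\pi$ to $E_3$. So the ring has a $\Zpb$-point $s_1$, and $s_1$ is automorphic.

\subsection{Proof of Theorem \ref{lift}}

Choose a prime $q'$ which is unramified in $\Omega_1E_3$ and splits completely in $\Q(\zeta_{4n},p^{1/2n})$. The subfield of $\Q(\zeta_{q'})$ of degree $2n$ is totally real, and $p$ splits completely in it. Let $M$ be its compositum with $E_3$. Then $M/E_3$ is cyclic of degree $2n$ and linearly disjoint from $\Omega_1E_3$. Each $w$ splits into places $w_1,\dots,w_{2n}$ of $M$.

By Lemma \ref{char}, applied with the field $\Omega_1E_3$, there are characters $\theta_1,\theta_2$ of $G_M$ with $\theta_1\theta_1^c=\theta_2\theta_2^c=\epsilon^{1-2n}$ and with the following weights: at $w_i$, the character $\theta_1$ has the weights of $\chi_{w,i}$, and $\theta_2$ has the weights of $\epsilon^{-Ci}$. After multiplying $\theta_2$ by the Teichm\"uller lift of $\bar\theta_1/\bar\theta_2$, we have $\bar\theta_1=\bar\theta_2$. Call this character $\bar\theta$.

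By Lemma \ref{char} (3), the $\Gal(M/E_3)$-conjugates of $\bar\theta$ remain distinct over $M\Omega_1$. So $\Ind_M^{E_3}\bar\theta$ is absolutely irreducible over $\Omega_1E_3$. Its polarized extension has image of order prime to $p$. By Lemma \ref{tensor},
\[
\bar t=\bar s\otimes\Ind_M^{E_3}\bar\theta
\]
is quasi-adequate.

Choose a solvable totally real extension $F_4/F_3$, linearly disjoint from the compositum of $\Omega_1M$ and the field cut out by $\Ind\bar\theta$, with the following properties: the $\Ind\theta_i$ become unramified outside $p$, and the $\theta_i$ become crystalline with trivial reduction at all places above $p$. Over $F_4$ consider
\[
t_1=s_1\otimes\Ind\theta_1,\qquad t(r)=\hat s(r)\otimes\Ind\theta_2 .
\]
These are lifts of $\bar t$ with the same multiplier. Both $t_1$ and $t(r^{\univ})$ are unramified outside $p$. At a place of $E_4$ above $w$, for every $\Zpb$-point $r$ of $R_v$, we have
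\begin{equation}\label{conn}
t_1^\circ\sim\bigoplus_{i,i'}\epsilon^{-Ci}\chi_{w,i'}\sim t(r)^\circ .
\end{equation}
These representations are regular, by the choice of $C$.

Let $R'$ be the ring of Section 2.4 for $\bar t|_{G_{F_4}}$, the multiplier of $t_1$, the places above $p$, and the components given by (\ref{conn}). The representation $t_1^\circ$ is induced from $s_1^\circ\otimes\theta_1$ over $MF_4$, so it is automorphic by (A1) and (A2). By Theorem \ref{Thorne} (b), $R'$ is finite over $\cO$ and its $\Zpb$-points are automorphic.

Each $R_v$ is reduced and $\cO$-flat. So (\ref{conn}) shows that $t(r^{\univ})$ satisfies the local conditions defining $R'$, and we obtain a homomorphism $R'\to R$. Modulo $\mathfrak m_{R'}R$, the representation $t(r^{\univ})$ is equivalent to $\bar t$, so it has finite image. On an open subgroup it contains a twist of $r^{\univ,\circ}$ by a character with values in $\F^\times$. Hence $r^{\univ}\bmod\mathfrak m_{R'}R$ also has finite image. By Proposition \ref{ring} (2) and Nakayama's lemma, $R$ is finite over $R'$, and hence over $\cO$.

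Since $\dim R\ge1$, the ring $R$ has a $\Zpb$-point $r$. The representation
\[
t(r)^\circ=\Ind_{EMF_4}^{E_4}(r^\circ\otimes\psi\theta_2)
\]
is automorphic. By (A2) and (A1), $r^\circ$ is automorphic over the CM field $EMF_4$. This completes the proof. \qed

\section{Heisenberg representations}

In this section we construct representations to which Theorem \ref{lift} applies, and we prove the main results. Fix $\ell\in S$ with $\ell\ne p$, and a number field $L\subset\Q_S$. Enlarging $L$, we assume that it is Galois over $\Q$ and contains $\zeta_p$, $\sqrt[p]{p}$ and $\zeta_{\ell^2}$. Put $\Delta=\Gal(L/\Q)$.

\subsection{An auxiliary $\ell$-adic representation}

Let $G^{\cm}$ be the closed normal subgroup of $G_S$ generated by the products of two complex conjugations. Its image in $\Gal(\Q(\zeta_p,\sqrt[p]{p})/\Q)$ has order $p$. So its image in $\Delta$ has at least three elements.

\begin{lemma}\label{V}
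There is a semisimple $\Q_\ell$-representation $V$ of $G_S$ with the following properties.

\noindent
$(1)$ Every element which acts trivially on $V$ fixes $L$.

\noindent
$(2)$ $V^{G^{\cm}}=0$.

\noindent
$(3)$ Suppose that $\ell$ is odd. If $g$ lies in a decomposition group at $p$ and $g(\zeta_\ell)=\zeta_\ell^{-1}$, then no eigenvalue of $g$ on $V$ has reduction in $\F_\ell$.
\end{lemma}

\begin{proof}
We first define a representation $V_0$. If $\ell=2$, put $V_0=\Q_\ell$.

Suppose that $\ell$ is odd. Let $d>\ell^3\#\Delta$ be a power of $2$. Let $t$ be an odd prime dividing $p^{d/2}+1$, so that $p$ has order $d$ modulo $t$. Consider the group $\Z/t\rtimes\Z/2d$, in which a generator $\phi$ of the second factor acts by multiplication by $p$. It is a tame quotient of $G_{\Q_p}$, with inertia subgroup $\Z/t$.

Let $\sigma$ be induced from a faithful character of $\Z/t\times\langle\phi^d\rangle$. It is irreducible of dimension $d$, and $\sigma(\phi^d)=-1$. It is symplectic, because it is induced from a two-dimensional representation of $\Z/t\rtimes\langle\phi^{d/2}\rangle$ with trivial determinant. Let $V_0$ be the $\ell$-adic representation provided by Theorem \ref{KLS}, regarded over $\Q_\ell$.

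In both cases, $W=V_0\otimes\Q_\ell[\Delta]$ is semisimple. Let $V$ be the $G_S$-stable complement of $W^{G^{\cm}}$. It is spanned by the vectors $(\gamma-1)x$ with $\gamma\in G^{\cm}$ and $x\in W$, and it satisfies (2).

Suppose that $g$ acts trivially on $V$. Take $x=x_0\otimes1$ with $x_0\ne0$, and take $\gamma\in G^{\cm}$ with image $\bar\gamma\ne1$ in $\Delta$. The vector $(\gamma-1)x$ is fixed by $g$, and its support in $\Delta$ is $\{1,\bar\gamma\}$. So $\bar g\in\{1,\bar\gamma\}$. There are at least two choices of $\bar\gamma$, hence $\bar g=1$. This proves (1).

Let $g$ be as in (3), and let $u$ be the $2$-adic valuation of its image in $\Gal(\overline{\F}_p/\F_p)=\widehat{\Z}$. Then $2^u<\ell$. The $2$-part of $\sigma(g)$ has order $2d/2^u$, and one of its powers is $-1$. So the order of every eigenvalue of $\sigma(g)$ is divisible by $2d/2^u$. The same is true after reduction modulo $\ell$, since $\ell$ is odd.

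Up to conjugacy over $\F_\ell$, the reduction of an eigenvalue of $g$ on $W$ is the product of such a reduction, an element of $\F_{\ell^2}^\times$, and a root of unity of order dividing $\#\Delta$. As $2d/2^u>(\ell^2-1)\#\Delta$, this product does not lie in $\F_\ell$.
\end{proof}

\subsection{Independent cocycles}

For $k\ge2$, put $E^{(k)}=\Q(\zeta_{\ell^k})$. Let $F^{(k)}$ be its maximal real subfield, and put $G^{(k)}=\Gal(\Q_S/F^{(k)})$. The characters $\delta$ of the groups $G^{(k)}$ are restrictions of one another. Put $V^*=\mathrm{Hom}(V,\Q_\ell(\delta))$.

For a $\Q_\ell$-representation $U$ of $G^{(k)}$, write $h^i(U)=\dim H^i(G^{(k)},U)$. Tate's global Euler characteristic formula gives
\begin{equation}\label{Euler}
h^0(U)-h^1(U)+h^2(U)=-\sum_{v\mid\infty}\dim U^{c_v=-1},
\end{equation}
where $v$ runs over the real places of $F^{(k)}$.

\begin{lemma}\label{H2}
We have $H^2(G^{(k)},\Q_\ell(\delta))=0$.
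\end{lemma}

\begin{proof}
By class field theory, a homomorphism $\Gal(\Q_S/E^{(k)})\to\Q_\ell$ is determined by its restriction to $(\cO_{E^{(k)}}\otimes\Z_\ell)^\times$. The minus part of this group has rank $[F^{(k)}:\Q]$. Hence $h^1(\Q_\ell(\delta))\le[F^{(k)}:\Q]$. Since $h^0(\Q_\ell(\delta))=0$, the assertion follows from (\ref{Euler}).
\end{proof}

\begin{proposition}\label{cocycles}
Let $k$ be sufficiently large, put $G=G^{(k)}$, and let $N$ be the kernel of the action of $G$ on $V\oplus V^*$. There exist $G$-stable $\Z_\ell$-lattices $Y\subset V$ and $Y^*\subset V^*$, and cocycles $a\colon G\to Y$ and $b\colon G\to Y^*$, such that
\[
(a,b)\colon N\to Y\oplus Y^*
\]
is surjective.
\end{proposition}

\begin{proof}
Choose $k_0$ for which the number of irreducible summands of $V\oplus V^*$ under $G^{(k_0)}$ is maximal. Decompose $V$ and $V^*$ into irreducible summands, and list all of these as $U_1,\dots,U_z$. They remain irreducible under $G^{(k)}$ for every $k\ge k_0$.

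By Lemma \ref{V} (2), $G^{\cm}$ acts non-trivially on each $U_i$. So some complex conjugation has the eigenvalue $-1$ on $U_i$. By (\ref{Euler}),
\[
\dim Z^1(G^{(k)},U_i)\ge h^1(U_i)\ge[F^{(k)}:F^{(k_0)}].
\]
On the other hand, there is an integer $B$ such that every compact subgroup of the affine group of $V\oplus V^*$ is topologically generated by $B$ elements. Indeed, such a subgroup embeds in a fixed group $\GL_m(\Z_\ell)$, which has finite rank \cite{DDMS}. Take $k$ with $[F^{(k)}:F^{(k_0)}]>B\dim V$.

We construct cocycles $a_i\colon G\to U_i$ and stable lattices $Y_i\subset U_i$ such that
\[
a_i(G)=Y_i,\qquad(a_1,\dots,a_i)(N)=Y_1\oplus\dots\oplus Y_i.
\]
Suppose that $a_1,\dots,a_{i-1}$ are given. The cocycle $(a_1,\dots,a_{i-1},0,\dots,0)$ defines an affine action of $G$ on $V\oplus V^*$. Let $N_i\subset N$ be its kernel, and choose $g_1,\dots,g_B\in G$ which generate $G/N_i$ topologically. By the dimension estimate, there is a non-zero cocycle $a_i\colon G\to U_i$ vanishing at $g_1,\dots,g_B$.

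The zero set $H$ of $a_i$ is a closed subgroup, and $G=N_iH$. As $a_i(gh)=a_i(g)$ for $h\in H$, we get $a_i(G)=a_i(N_i)$. Call this set $Y_i$. The restriction of $a_i$ to the normal subgroup $N_i$ is a $G$-equivariant homomorphism. So $Y_i$ is a non-zero compact $G$-stable subgroup of the irreducible representation $U_i$, that is, a lattice. The earlier cocycles vanish on $N_i$, which gives the second equality.

Finally we take $(a,b)=(a_1,\dots,a_z)$.
\end{proof}

\subsection{Construction of the representation}

Fix $k$ as in Proposition \ref{cocycles}, with $\ell^k>p+1$, and put $E=E^{(k)}$ and $F=F^{(k)}$. The group $G$ acts on $V$ and on $Y$ by
\[
g*x=gx+a(g).
\]
Let $\mathrm{Aff}$ be the space of affine functions $V\to\Q_\ell$, with the action $(gf)(x)=\delta(g)f(g^{-1}*x)$. Taking linear parts gives an exact sequence of $G$-modules
\[
0\to\Q_\ell(\delta)\to\mathrm{Aff}\to V^*\to0.
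\]
By Lemma \ref{H2}, $b$ lifts to a cocycle $g\mapsto f_g$ with values in $\mathrm{Aff}$. Thus $f_g$ has linear part $b(g)$, and
\begin{equation}\label{cocyc}
f_{gh}(x)=f_g(x)+\delta(g)f_h(g^{-1}*x).
\end{equation}

For an integer $m$, put $Y_0=\{x\in V\mid\langle Y^*,x\rangle\subset\ell^m\Z_\ell\}$. This is a stable lattice. We take $m$ so large that $Y_0\subset Y$ and that every element of $G$ whose linear action on
\[
A=Y/Y_0
\]
is trivial fixes $L$. This is possible by Lemma \ref{V} (1) and the compactness of $G$. Put $n=\#A$, and choose a character $\mathrm e\colon\Q_\ell\to\Zpb^\times$ with kernel $\ell^m\Z_\ell$.

We index the rows and columns of matrices by $A$. Let $\mathsf P(g)$ be the permutation matrix of $x\mapsto g*x$. Let $\mathsf D(g)$ be the diagonal matrix with entries $\mathrm e(f_g(x))$, which is well defined because $b(g)\in Y^*$. Put
\[
r_0(g)=\begin{cases}(\mathsf D(g)\mathsf P(g),1)&\text{if }\delta(g)=1,\\ (\mathsf D(g)\mathsf P(g),1)\,j&\text{if }\delta(g)=-1.\end{cases}
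\]

\begin{proposition}\label{Heis}
$(1)$ The map $r_0$ is a polarized representation with finite image and multiplier $\delta$.

\noindent
$(2)$ We have $N\subset\Gal(\Q_S/E(\zeta_p))$, and $\bar r_0^\circ(N)$ is an absolutely irreducible $\ell$-group.

\noindent
$(3)$ If $g\in\Gal(\Q_S/E)$ and $\bar r_0^\circ(g)$ is scalar, then $g$ fixes $L$.
\end{proposition}

\begin{proof}
(1) The element $j$ commutes with permutation matrices and inverts diagonal matrices. Conjugation by $\mathsf P(g)$ sends the diagonal matrix with entries $u(x)$ to the one with entries $u(g^{-1}*x)$. So (\ref{cocyc}) says that $r_0$ is a homomorphism. It is locally constant, and $\nu\circ r_0=\delta$.

\noindent
(2) The group $N$ fixes $L$ and $F$, so it fixes $E(\zeta_p)$. For $g\in N$, the matrix $r_0^\circ(g)$ is the product of an $\ell$-power root of unity, the multiplication by the character $\mathrm e(\langle b(g),\cdot\rangle)$ of $A$, and the translation by $a(g)$. Hence the image of $N$ is an $\ell$-group.

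By Proposition \ref{cocycles}, the pair $(a(g),b(g))$ takes every value in $Y\oplus Y^*$. By the definition of $Y_0$, the characters $\mathrm e(\langle y^*,\cdot\rangle)$ separate the points of $A$, so they are all the characters of $A$. Since $p\nmid n$, their reductions span the diagonal matrices over $\F$. Their products with the translations therefore span $M_n(\F)$.

\noindent
(3) We have $\mathsf P(g)=1$. So the affine action of $g$ on $A$ is trivial, and hence so is its linear action. By the choice of $m$, $g$ fixes $L$.
\end{proof}

\subsection{Crystalline lifts at the places above $p$}

\begin{proposition}\label{loc}
The representation $\bar r_0$ satisfies condition $(2)$ of Theorem \ref{lift}.
\end{proposition}

\begin{proof}
If $v$ splits in $E$, this is Theorem \ref{EG}. For $\ell=2$, every $v\mid p$ splits. Otherwise we would have $p^i\equiv-1\bmod2^k$ for some $i$. Then $i$ would be odd, and so $2^k\mid p+1$, contrary to the choice of $k$.

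Suppose now that $\ell$ is odd and that $v$ is inert. Put $D=G_{F_v}$, and let $D^0$ be the kernel of $\delta$ on $D$. Every $g\in D\smallsetminus D^0$ inverts $\zeta_\ell$. By Lemma \ref{V} (3), such a $g$ has no non-zero fixed vector in $V$ or in $\mathrm{Hom}(V,\Q_\ell(1))$, and $g-1$ is bijective on $Y$ and on $A$.

Local duality and the local Euler characteristic formula now give $H^1(D,V)=0$. So the affine action of $D$ on $V$ has a fixed point $x_0$. Each $g\in D\smallsetminus D^0$ has exactly one fixed point in each of $V$, $Y$ and $A$. It follows that $x_0\in Y$, and that the stabilizer of every point of $A\smallsetminus\{x_0\}$ lies in $D^0$. Thus each $D$-orbit other than $\{x_0\}$ is the union of two $D^0$-orbits. We obtain a partition
\[
A=\{x_0\}\sqcup A^+\sqcup A^-
\]
in which $D^0$ preserves $A^+$ and $A^-$, while $D\smallsetminus D^0$ exchanges them.

Accordingly, $r_0|_D$ has a block of size one and a complementary block. On $D^0$ the first block is the character $g\mapsto\mathrm e(f_g(x_0))$. It is unramified, because $g\mapsto f_g(x_0)$ is a homomorphism $D^0\to\Q_\ell$. We leave this block unchanged.

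Fix $\sigma\in D\smallsetminus D^0$. The second block has the form
\[
g\mapsto\begin{pmatrix}\rho^+(g)&0\\0&\rho^-(g)\end{pmatrix}\quad(g\in D^0),\qquad
\sigma\mapsto\begin{pmatrix}0&X_1\\X_2&0\end{pmatrix}j.
\]
Over any ring, the homomorphisms of this form correspond bijectively to the pairs consisting of a representation $\rho^+$ of $D^0$ and an invertible matrix $X_2$. Indeed, multiplying out the blocks shows that the relations are equivalent to
\[
X_1=\rho^+(\sigma^2)\,{}^tX_2,\qquad
\rho^-(\sigma g\sigma^{-1})=X_2\,{}^t\rho^+(g)^{-1}X_2^{-1}.
\]

By Theorem \ref{EG}, we can replace $\rho^+$ by a crystalline, regular, potentially diagonalizable representation with the same reduction. After a twist by a power of $\epsilon^{p-1}$, all its weights are positive. The corresponding $\rho^-$ is then crystalline, regular and potentially diagonalizable, with negative weights. Together with the first block, which has weight $0$, this gives the required lift.
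\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{MThm2}]
The field $E$ is unramified at $p$, while $F(\zeta_p)/F$ is totally ramified above $p$. So $E\not\subset F(\zeta_p)$. By Propositions \ref{Heis} and \ref{loc}, Theorem \ref{lift} applies to $r_0$, with $\Sigma$ the set of places above $S$. Let $r$ be the resulting lift and put $\rho=r^\circ$. Since the multiplier is $\delta$, we have $\rho^c\simeq\rho^\vee$. This gives (1) and (2), and (3) follows from Proposition \ref{Heis}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{dense}]
It is enough to approximate a function which factors through $\Gal(L/\Q)$ for a finite Galois extension $L\subset\Q_S$. Take $(E,\rho)$ as in Theorem \ref{MThm2}, and regard $U=\Ind_E^{\Q}\rho$ as a $\Q_p$-representation of some dimension $d$. It is an object of $\Rep^{\aut}(G_S)$, and its kernel fixes $L$.

So our function is a continuous function on the image of $G_S$, which is a compact subset of $M_d(\Q_p)$. By Mahler's theorem, it is a uniform limit of polynomials in the matrix entries. Such a polynomial is a matrix coefficient of a direct sum of tensor powers of $U$.
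\end{proof}

\begin{proof}[Proof of Theorem \ref{MThm1}]
Let $T$ be a torsion representation killed by $p^m$. Let $G_S$ act on spaces of continuous functions by right translation. An embedding of abelian groups $\lambda\colon T\to(\Z/p^m)^z$ gives a $G_S$-equivariant embedding
\[
T\hookrightarrow C(G_S,\Z/p^m)^z,\qquad x\mapsto(g\mapsto\lambda(gx)).
\]
By Corollary \ref{dense}, each of the finitely many functions which occur here is the reduction of a $\Z_p$-valued matrix coefficient of an object of $\Rep^{\aut}(G_S)$. The translates of these coefficients span a finite-dimensional subspace $U\subset C(G_S,\Q_p)$. It is a subquotient of a direct sum of such objects, so it belongs to $\Rep^{\aut}(G_S)$.

Put $\Lambda_0=(U\cap C(G_S,\Z_p))^z$. This is a stable lattice in $U^z$. The quotient $\Lambda_0/p^m\Lambda_0$ embeds in $C(G_S,\Z/p^m)^z$, and its image contains $T$. Let $\Lambda\subset\Lambda_0$ be the inverse image of $T$. Then $T\simeq\Lambda/p^m\Lambda_0$.
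\end{proof}

\begin{proof}[Proof of Corollary \ref{local}]
Put $S=\{p,\ell\}$, and let $T$ be a torsion representation of $G_K$. By \cite{CC}, $G_K$ is a closed subgroup of $G_S$. So the action on $T$ factors through the image $H$ of $G_K$ in a finite quotient $\Delta$ of $G_S$. Then $T$ is a $G_K$-submodule of $\Ind_H^\Delta T$. We apply Theorem \ref{MThm1} to the latter module and take the inverse image of $T$ in the larger lattice.
\end{proof}

\noindent
The last argument applies to any closed subgroup of $G_S$. In particular, it gives the conclusion of Theorem \ref{MThm1} for the torsion representations of $\Gal(\Q_S/F')$, where $F'$ is any number field in $\Q_S$.

\subsection{Some remarks}

\subsubsection{Connection with the local problem}

The Hodge--Tate weights in Theorem \ref{MThm1} cannot be bounded independently of $T$. Indeed, such a bound would pass to Corollary \ref{local} and contradict \cite{CL}, Theorem 5.4.

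A twist by a large power of $\epsilon^{(p-1)p^m}$ does not change a representation killed by $p^m$, and it gives all the weights the same sign. So the two lattices in Corollary \ref{local} are described, after such a twist, by free $(\varphi,\hat G)$-modules \cite{Li}. This recovers, for $p$ odd and $K/\Q_p$ finite, the equality of the three categories compared in \cite{Oz}, Section 5.7. That equality also follows from \cite{GL}. The new point is that the ambient crystalline representation can be taken to be global, pure, and unramified outside $\{p,\ell\}$.

\subsubsection{Connection with Serre-type conjectures}

P.~Scholze's construction \cite{Sch} finds the Galois representation of a torsion class for $\GL_n$ inside the reduction of a self-dual automorphic Galois representation of larger dimension. Together with the conjectures of A.~Ash and W.~Sinnott \cite{AS}, this suggests a statement like Theorem \ref{MThm1} for semisimple representations, and it suggests that a second prime in $S$ is unnecessary. Our proof needs the second prime to construct the Heisenberg group, and it needs $p$ to be odd in Theorems \ref{potaut} and \ref{Thorne}. We therefore leave the following open.

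\begin{question}
Does the equality $\Rep^{\mathrm{cris}}_{\tor}(G_S)=\Rep_{\tor}(G_S)$ hold for $S=\{p\}$? Does it hold for $p=2$?
\end{question}

\end{document}
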